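# Fundamental groups of Stein Oka manifolds have subexponential growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every holomorphic map from an Oka manifold to a Stein manifold, the image of the fundamental group has subexponential growth. Hence no Stein Oka manifold is homotopy equivalent to a wedge of two circles. This settles in the negative the Stein form of Gromov's realization problem, Lárusson's question on acyclic embeddings into elliptic Stein manifolds, and Ritter's question on complexified Margulis spacetimes. A finitely generated group that is not of intermediate growth is the fundamental group of a Stein Oka manifold if and only if it is virtually nilpotent.

## 1. Introduction

Manifolds are second countable and, unless stated otherwise, connected. A complex manifold $Y$ is *Oka* if every holomorphic map to $Y$ from a neighbourhood of a compact convex set in any $\mathbb C^k$ is a uniform limit on that set of entire maps. Manifolds that are elliptic in Gromov's sense are Oka, and for Stein manifolds the two notions coincide [Gr, Fo]. An *acyclic embedding* is a proper holomorphic embedding that is a homotopy equivalence.

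### The problems and previous results

Gromov [Gr, 0.7.B″] asked whether every finite CW complex is homotopy equivalent to an Oka manifold. Guo, Kusakabe and Wang [GKW] recently proved that it is, using the local characterization of Oka manifolds in [ADGWX]. They also proved that every Stein manifold embeds acyclically into an Oka domain in some $\mathbb C^N$. They leave open the problem of realizations that are both Stein and Oka. We answer the following three questions.

- **Q1 (Stein realization).** Is every finite connected CW complex homotopy equivalent to a Stein Oka manifold?
- **Q2 (Lárusson; see [La], [R2, §4]).** Does every Stein manifold embed acyclically into an elliptic Stein manifold?
- **Q3 (Ritter [R2, §3]).** Let the free group $F_2$ act on $\mathbb C^3$ by the complexification of Margulis's proper affine action on $\mathbb R^3$. Is the elliptic manifold $\mathbb C^3/F_2$ Stein?

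Ritter answered Q2 positively for open Riemann surfaces with abelian fundamental group [R1]. He also showed that a positive answer to Q3 would extend this to all open Riemann surfaces [R2].

The known restrictions on fundamental groups require algebraic, compactifiable or homogeneous structure:

- Algebraically elliptic manifolds have finite fundamental groups [GKW].
- Compact Kähler Oka manifolds have virtually abelian fundamental groups. This is deduced in [GKW] from the recent proof of Campana's abelianity conjecture. For special quasi-Kähler manifolds, see [QK].
- Stein solvmanifolds have virtually nilpotent fundamental groups [HO]; see also [Lo].

On the other hand, every countable group is the fundamental group of an Oka manifold, and also of a Stein manifold [GKW]. I know of no earlier restriction on the homotopy type of a general manifold that is both.

### New results

For a nonempty finite subset $S$ of a group, let $S^\ell$ be the set of products of $\ell$ elements of $S$, and put
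$$h(S)=\limsup_{\ell\to\infty}\frac1\ell\log|S^\ell|.$$
A group has *subexponential growth* if $h(S)=0$ for all $S$, and *exponential growth* otherwise. For finitely generated groups these are the usual notions. A group of subexponential growth is amenable and contains no free semigroup of rank two.

**Theorem A.** *Let $Y$ be an Oka manifold.*

1. *For every holomorphic map $f:Y\to X$ to a Stein manifold, the group $f_*\pi_1(Y)$ has subexponential growth.*
2. *If $\pi_1(Y)$ has exponential growth, then some compact subset of $Y$ has no Stein open neighbourhood.*

**Corollary B.** *The fundamental group of every Stein Oka manifold has subexponential growth. This includes Stein manifolds with the density property and Stein manifolds covered by $\mathbb C^n$. In particular, Q1–Q3 have negative answers:*

1. *No Stein Oka manifold is homotopy equivalent to $S^1\vee S^1$.*
2. *An open Riemann surface embeds acyclically into an elliptic Stein manifold if and only if its fundamental group is abelian. For example, $\mathbb C\setminus\{0,1\}$ does not.*
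3. *The manifold $\mathbb C^3/F_2$ is not Stein, nor an increasing union of Stein domains.*

Apart from groups of intermediate growth, the obstruction is sharp for finitely generated groups.

**Theorem C.** *Let $\Gamma$ be a finitely generated group that is not of intermediate growth, for example a linear, solvable or hyperbolic group. Then $\Gamma$ is the fundamental group of a Stein Oka manifold if and only if it is virtually nilpotent. A finite aspherical complex with fundamental group $\Gamma$ is homotopy equivalent to a Stein Oka manifold under exactly the same condition.*

The counting estimate behind Theorem A also gives the following.

**Theorem D.** *Let $\widetilde X\to X$ be a connected Galois covering of a Stein or quasi-projective manifold. If the deck group has exponential growth, then $\widetilde X$ carries a nonconstant bounded plurisubharmonic function.*

This is a plurisubharmonic analogue of results on harmonic functions by Lyons and Sullivan [LS] and Polymerakis [Po]. The corresponding statement for bounded holomorphic functions is false [LZ]. Theorem D also yields a second proof, independent of Section 2, of the first sentence of Corollary B.

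### The method

Our construction resembles the device behind Pavlov's theorem that the projective model structure on smooth sets has no counterpart on diffeological spaces [Pa, §6]. He splices infinitely many bumps, damped by factors $3^{-n^2}$, into one smooth curve with a prescribed itinerary between two faces of a horn. That curve produces an obstruction in the fundamental group.

Q2 is a question of the same kind. It asks whether a fibrant replacement, which exists among simplicial presheaves, can be found among Stein manifolds. Section 2 carries out a holomorphic splice. Holomorphic bumps cannot have disjoint supports, so we correct their mismatches by a series damped by $e^{-(t-j)^2}$. In an Oka manifold, every infinite word in a finite set of loops is then traced by a holomorphic strip of any prescribed width, inside a compact set independent of the word.

For the counting we use Monge–Ampère mass. Section 3 shows that in a Stein $n$-manifold, strips of half-width $R$ can reach only $O(e^{n\pi\ell/2R})$ homotopy classes in time $\ell$. Letting $R\to\infty$ proves Theorem A.

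No theorem of [Pa] is needed. The gluing step is a uniform version of the usual Cartan splitting argument, and the mass estimate adapts the Bedford–Taylor comparison argument.

### Standard facts

We abbreviate plurisubharmonic to psh.

**(F1) Oka manifolds** [Fo, Theorem 5.4.4 and §5.6]. Let $Y$ be Oka, $Z$ Stein, and $Z'\subset Z$ a closed analytic subset. A continuous map $Z\to Y$ whose restriction to $Z'$ is holomorphic is homotopic, relative to $Z'$, to a holomorphic map. Complex Lie groups and Stein manifolds with the density property are Oka. The Oka property passes up and down unramified coverings.

**(F2) Stein manifolds** [Fo, Chapters 2–3; St]. A Stein manifold $X$ has a smooth strictly psh exhaustion function. It embeds as a closed submanifold of some $\mathbb C^N$, and it is a holomorphic retract of an open neighbourhood there. Coverings of $X$, free quotients of $X$ by finite groups, and principal $\mathbb C^*$-bundles over $X$ are Stein.

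**(F3) Pluripotential theory** [BT]. A bounded psh function $u$ on an $n$-manifold $\Omega$ defines a positive measure
$$(dd^cu)^n=dd^c\bigl(u\,(dd^cu)^{n-1}\bigr).$$
Its mass on a fixed compact set is bounded uniformly over all $u$ with $|u|\le1$ on a fixed neighbourhood of that set. This is the Chern–Levine–Nirenberg inequality.

For an open set $V\Subset\Omega$, the *relative extremal function* $u_{V,\Omega}$ is the upper semicontinuous regularization of
$$\sup\{\varphi:\ \varphi\text{ psh on }\Omega,\ \varphi\le0,\ \varphi|_V\le-1\}.$$
It is psh, takes values in $[-1,0]$, and equals $-1$ on $V$. Its Monge–Ampère measure is supported in $\overline V$.

## 2. Splicing loops into wide strips

Fix $R>0$. For $j\in\mathbb Z$ put
$$\Sigma=\{t\in\mathbb C:|\operatorname{Im}t|<R\},$$
$$A_j=\{t\in\Sigma: j-\tfrac14<\operatorname{Re}t<j+\tfrac54\},\qquad O_j=\{t\in\Sigma:|\operatorname{Re}t-j|<\tfrac14\}.$$
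The rectangles $A_j$ cover $\Sigma$. Only consecutive ones meet, and $A_{j-1}\cap A_j=O_j$.

Let $\mathcal A$ be the Banach space of uniformly bounded sequences of holomorphic maps $x_j:A_j\to\mathbb C^m$, with the supremum norm. Define $\mathcal B$ in the same way using the sets $O_j$.

**Lemma 2.1.** *There is a bounded linear operator $T:\mathcal B\to\mathcal A$ such that $x=Tc$ satisfies $x_j-x_{j-1}=c_j$ on $O_j$ for every $j$.*

*Proof.* Choose a smooth function $\chi$ of $\operatorname{Re}t$ that equals $0$ for $\operatorname{Re}t\le-1/8$ and $1$ for $\operatorname{Re}t\ge1/8$. Put $\chi_j(t)=\chi(t-j)$ and $g_j(t)=e^{(t-j)^2}c_j(t)$. Define
$$w_j(t)=\frac1\pi\int_{O_j}\frac{g_j(\zeta)\,\partial_{\bar\zeta}\chi_j(\zeta)}{t-\zeta}\,dA(\zeta).$$
The function $w_j$ is continuous. On $\Sigma$ it satisfies $\bar\partial w_j=g_j\bar\partial\chi_j$, where the right side is extended by zero.

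Extending the cut-off terms by zero, we obtain holomorphic maps
$$P_j=w_j+(1-\chi_j)g_j\quad\text{on }\Sigma\cap\{\operatorname{Re}t>j-\tfrac14\},$$
$$Q_j=w_j-\chi_jg_j\quad\text{on }\Sigma\cap\{\operatorname{Re}t<j+\tfrac14\}.$$
They satisfy $P_j-Q_j=g_j$ on $O_j$. Both are bounded by $C\|c\|$, with $C$ depending only on $R$ and $\chi$.

On $A_k$ set
$$x_k(t)=\sum_{j\le k}e^{-(t-j)^2}P_j(t)+\sum_{j>k}e^{-(t-j)^2}Q_j(t).$$
Every term is defined on $A_k$. Since $|e^{-(t-j)^2}|\le e^{R^2}e^{-(\operatorname{Re}t-j)^2}$, the series converge uniformly and $|x_k|\le C'\|c\|$, with $C'$ independent of $k$. Finally, on $O_k$,
$$x_k-x_{k-1}=e^{-(t-k)^2}(P_k-Q_k)=c_k.\qquad\square$$

Now let $Y$ be an Oka manifold of dimension $m\ge1$, with universal covering $q:\widetilde Y\to Y$. Let $B_a\subset\mathbb C^m$ be the open ball of radius $a$ about $0$. Use a chart to identify a neighbourhood of a point $y_0\in Y$ with $B_2$, so that $y_0=0$. Fix a lift $\widetilde B_2\subset\widetilde Y$, and write $\widetilde B_a$ for its part over $B_a$. This choice identifies $\pi_1(Y,y_0)$ with the deck group.

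**Proposition 2.2.** *For every nonempty finite set $S\subset\pi_1(Y,y_0)$ and every $R>0$, there is a connected compact set $L\subset Y$ containing $\overline B_{3/2}$ with the following property. For every sequence $(s_j)_{j\in\mathbb Z}$ in $S$, there is a holomorphic map $\widetilde F:\Sigma\to q^{-1}(L)$ such that*
$$\widetilde F(O_0)\subset\widetilde B_1,\qquad \widetilde F(O_\ell)\subset s_0s_1\cdots s_{\ell-1}\widetilde B_1\quad(\ell\ge1).$$

*Proof.* **Step 1: one bump for each letter.** For each $s\in S$ there is a continuous map $H_s:B_2\times\mathbb C\to Y$ such that
$$H_s(x,0)=H_s(x,1)=x$$
and the loop $H_s(0,\cdot)|_{[0,1]}$ represents $s$. To construct it, let $\operatorname{Re}\tau$ run from $0$ to $1$, and successively contract $B_2$ to its centre, traverse the loop, and expand again. By (F1), applied to the subvariety $B_2\times\{0,1\}$, we may take $H_s$ holomorphic.

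Put $M=\max(1,\|T\|)$ and $\varepsilon=1/(8M)$. Choose $\eta>0$ such that, for all $s\in S$,
$$H_s(x,\tau)\in B_2\quad\text{and}\quad|H_s(x,\tau)-x|\le\varepsilon \tag{1}$$
whenever $|x|\le3/2$ and $\operatorname{dist}(\tau,\{0,1\})\le\eta$.

By Runge's theorem there is a polynomial $E$ with $|E|<\eta$ on $\overline O_0$ and $|E-1|<\eta$ on $\overline O_1$. Let $\Delta$ be a closed disc about $0$ containing $E(A_0)$, and put
$$L=\bigcup_{s\in S}H_s\bigl(\overline B_{3/2}\times\Delta\bigr).$$
This set is compact and connected, contains $\overline B_{3/2}$, and does not depend on the sequence $(s_j)$.

**Step 2: matching the bumps.** For $t\in A_j$ define
$$G_j(t,x)=H_{s_j}\bigl(x,E(t-j)\bigr).$$
For $t\in O_j$ and $|x|\le3/2$, condition (1) lets us write
$$G_j(t,x)=x+\alpha_j(t,x),\qquad G_{j-1}(t,x)=x+\beta_j(t,x),$$
where $\alpha_j$ and $\beta_j$ are holomorphic and bounded by $\varepsilon$. By Cauchy's estimate, both are $2\varepsilon$-Lipschitz in $x\in\overline B_1$.

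For $x=(x_j)$ in the closed unit ball of $\mathcal A$, define $c(x)\in\mathcal B$ by
$$c(x)_j(t)=\beta_j\bigl(t,x_{j-1}(t)\bigr)-\alpha_j\bigl(t,x_j(t)\bigr).$$
Then
$$\|Tc(x)\|\le2M\varepsilon=\tfrac14,\qquad \|Tc(x)-Tc(x')\|\le4M\varepsilon\|x-x'\|=\tfrac12\|x-x'\|.$$
So $x\mapsto Tc(x)$ has a fixed point $x$, and $\|x\|\le1/4$.

By Lemma 2.1, $x_j-x_{j-1}=c(x)_j$ on $O_j$. This says exactly that
$$G_j\bigl(t,x_j(t)\bigr)=G_{j-1}\bigl(t,x_{j-1}(t)\bigr)\qquad(t\in O_j).$$
Hence the formula $F(t)=G_j(t,x_j(t))$ for $t\in A_j$ defines a holomorphic map $F:\Sigma\to L$. Since $1/4+\varepsilon<1$, it maps every $O_j$ into $B_1$.

**Step 3: the itinerary.** Let $\widetilde H_s$ be the lift of $H_s$ that maps $B_2\times\{0\}$ onto $\widetilde B_2$. It maps $B_2\times\{1\}$ onto $s\widetilde B_2$. By (1) and connectedness, it maps $\overline B_1\times\{|\tau|\le\eta\}$ into $\widetilde B_2$, and $\overline B_1\times\{|\tau-1|\le\eta\}$ into $s\widetilde B_2$.

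Therefore the lift of $F|_{A_j}$ that maps $O_j$ into $\gamma\widetilde B_1$ maps $O_{j+1}$ into $\gamma s_j\widetilde B_1$. Take the lift $\widetilde F$ of $F$ with $\widetilde F(O_0)\subset\widetilde B_1$, and apply induction on $\ell$. $\square$

## 3. Counting sheets over a Stein manifold

Let $X$ be a Stein manifold of dimension $n\ge1$. Let $p:\widetilde X\to X$ be a principal $\Gamma$-bundle, where $\Gamma$ is a countable discrete group. We allow $\widetilde X$ to be disconnected.

A *sheet* is a nonempty connected open set $V\Subset\widetilde X$ on which $p$ is injective. Fix a sheet $V$ and put $U=p(V)$. Then $p^{-1}(U)$ is the disjoint union of the sets $\gamma V$, $\gamma\in\Gamma$.

Fix a smooth strictly psh exhaustion $\rho:X\to[0,\infty)$, and put
$$\tilde\rho=\rho\circ p,\qquad D_c=\{\tilde\rho<c\},\qquad \mu=(dd^c\tilde\rho)^n.$$
The open set $D_c$ and the positive volume form $\mu$ are $\Gamma$-invariant.

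**Lemma 3.1.** *Suppose $\overline V\subset D_c$. There are a psh function $u:D_c\to[-1,0]$ and a constant $C$ such that $u=-1$ on $V$ and*
$$\mu\{u<-\delta\}\le C\delta^{-n}\qquad\text{for all }\delta>0.$$

*Proof.* By (F2), each of the countably many components of $\widetilde X$ is Stein. So $\widetilde X$ has a smooth psh exhaustion $\sigma$. Put
$$\psi_k=\max(\tilde\rho-c,\ \sigma-k),\qquad \Omega_k=\{\psi_k<0\}.$$
The sets $\Omega_k$ are relatively compact in $\widetilde X$ and increase to $D_c$. Consider only $k\ge k_0$, where $\overline V\subset\Omega_{k_0}$, and let $u_k=u_{V,\Omega_k}$. By (F3),
$$\int_{\Omega_k}(dd^cu_k)^n=\int_{\overline V}(dd^cu_k)^n\le C_0, \tag{2}$$
with $C_0$ independent of $k$.

For a large constant $a_k$, the function $a_k\psi_k$ is at most $-1$ on $V$, so $u_k\ge a_k\psi_k$. Consequently $u_k>-\delta/2$ outside a compact subset of $\Omega_k$.

The psh function
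$$v=\delta\Bigl(\frac{\tilde\rho}{2c}-1\Bigr)$$
satisfies $-\delta\le v<-\delta/2$ on $D_c$. Hence $w=\max(u_k,v)$ equals $u_k$ outside a compact subset of $\Omega_k$. Thus $(dd^cw)^n-(dd^cu_k)^n$ is $dd^c$ of a compactly supported current, and the two measures have the same total mass.

On the open set $\{u_k<-\delta\}$ we have $w=v$. By (2),
$$\Bigl(\frac{\delta}{2c}\Bigr)^n\mu\{u_k<-\delta\}\le\int_{\Omega_k}(dd^cw)^n\le C_0 .$$

The functions $u_k$ decrease to a psh function $u:D_c\to[-1,0]$ with $u=-1$ on $V$. The sets $\{u_k<-\delta\}$ increase to $\{u<-\delta\}$. The lemma follows with $C=(2c)^nC_0$. $\square$

**Proposition 3.2.** *Let $L\subset X$ and $K\subset V$ be nonempty compact sets, and let $R>0$. Let $\Gamma_\ell$ be the set of $\gamma\in\Gamma$ for which there is a holomorphic map $F:\Sigma\to p^{-1}(L)$ with*
$$F(O_0)\subset K,\qquad F(\ell)\in\gamma K.$$
*Then there is a constant $C'$ such that*
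$$|\Gamma_\ell|\le C'e^{n\pi\ell/(2R)}\qquad\text{for all }\ell\ge1.$$

The constant $C'$ depends on $L$, but the exponent does not. This is what will allow us to let $R\to\infty$.

*Proof.* **Step 1: choices independent of $\ell$.** Enlarge $L$ so that it contains $p(K)$. Embed $X$ in $\mathbb C^N$, and let $r$ be a holomorphic retraction of an open neighbourhood onto $X$. Choose an open ball $b\subset\mathbb C^N$ about $0$ so small that $r$ is defined on $L+\overline b$ and
$$r\bigl(p(K)+\overline b\bigr)\subset U. \tag{3}$$
Choose $c$ larger than the maximum of $\rho$ on the compact set $p(\overline V)\cup r(L+\overline b)$. Let $u$ and $C$ be given by Lemma 3.1. By compactness of $p(K)$, there is $m_0>0$ such that
$$\int_{X\cap(x+b)}(dd^c\rho)^n\ge m_0\qquad\text{for all }x\in p(K). \tag{4}$$

**Step 2: thickening a strip.** Let $\gamma\in\Gamma_\ell$, with corresponding map $F$. Since $\Sigma\times b$ is simply connected, the map $(t,z)\mapsto r(pF(t)+z)$ has a holomorphic lift
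$$\Psi:\Sigma\times b\to D_c,\qquad\Psi(t,0)=F(t).$$
By (3) and connectedness,
$$\Psi(O_0\times b)\subset V,\qquad\Psi(\{\ell\}\times b)\subset\gamma V.$$

**Step 3: propagation along the strip.** Fix $z\in b$. The function $\varphi(t)=u(\Psi(t,z))$ is subharmonic and nonpositive on $\Sigma$, and it equals $-1$ on $O_0$. On the half-strip $\Sigma\cap\{\operatorname{Re}t>0\}$ consider the subharmonic function
$$\varphi(t)+e^{-\pi\operatorname{Re}t/(2R)}\cos\frac{\pi\operatorname{Im}t}{2R}.$$
Its upper limit is at most $0$ on the left edge, because $\varphi=-1$ near that edge. The same holds on the horizontal edges and at infinity, where the second term tends to $0$. By the maximum principle the function is nonpositive. At $t=\ell$ this gives
$$u\bigl(\Psi(\ell,z)\bigr)\le-e^{-\pi\ell/(2R)}\qquad(z\in b). \tag{5}$$

**Step 4: counting.** Put $x=pF(\ell)\in p(K)$. Since $r$ is the identity on $X$, the set $\Psi(\{\ell\}\times b)$ contains the lift of $X\cap(x+b)$ to $\gamma V$.

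Let $\delta=\tfrac12e^{-\pi\ell/(2R)}$. By (4) and (5),
$$\mu\bigl(\gamma V\cap\{u<-\delta\}\bigr)\ge m_0 .$$
The sheets $\gamma V$ are pairwise disjoint, so Lemma 3.1 gives $m_0|\Gamma_\ell|\le C\delta^{-n}$. $\square$

## 4. Proofs of Theorem A and Corollary B

*Proof of Theorem A(1).* We may assume that $Y$ and $X$ have positive dimension. Put $n=\dim X$. Let $p:\widetilde X\to X$ be the universal covering, and let $\tilde f:\widetilde Y\to\widetilde X$ be a lift of $f$. With compatible base points,
$$\tilde f(sy)=f_*(s)\tilde f(y)\qquad(s\in\pi_1(Y,y_0),\ y\in\widetilde Y).$$
Choose the chart on $Y$ so small that $\tilde f(\widetilde B_2)$ lies in a sheet $V$. Let $K\subset V$ be the image of the closure of $\widetilde B_1$.

Every nonempty finite subset of $f_*\pi_1(Y)$ has the form $f_*S$ with $S$ finite. Fix $R>0$, and let $L$ be given by Proposition 2.2. For any word $s_0\cdots s_{\ell-1}$ in $S$, extend it to a sequence indexed by $\mathbb Z$ and take the resulting strip $\widetilde F$.

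The map $\tilde f\circ\widetilde F$ takes values in $p^{-1}(f(L))$. It maps $O_0$ into $K$, and it maps $\ell$ into $f_*(s_0\cdots s_{\ell-1})K$. Thus $(f_*S)^\ell\subset\Gamma_\ell$, where $\Gamma_\ell$ is defined as in Proposition 3.2 for the compact sets $f(L)$ and $K$. Hence
$$h(f_*S)\le\frac{n\pi}{2R}.$$
Since $R$ is arbitrary, $h(f_*S)=0$. $\square$

*Proof of Theorem A(2).* Put $n=\dim Y$. Choose $S\subset\pi_1(Y)$ with $h(S)>0$, and then choose $R>n\pi/(2h(S))$. Let $L$ be given by Proposition 2.2.

Suppose $L$ has a Stein open neighbourhood $X\subset Y$. Since $L$ is connected, we may take $X$ connected. Apply Proposition 3.2 to the principal $\pi_1(Y)$-bundle $q^{-1}(X)\to X$, with $V=\widetilde B_{3/2}$ and $K$ the closure of $\widetilde B_1$. Proposition 2.2 gives $S^\ell\subset\Gamma_\ell$. So $h(S)\le n\pi/(2R)$, contrary to the choice of $R$. $\square$

*Proof of Corollary B.* The first assertion is Theorem A(1) for the identity map. The two classes of Stein manifolds mentioned are Oka by (F1).

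Statement (1) holds because $F_2$ has exponential growth.

For (2), the fundamental group of an open Riemann surface is free. If it is nonabelian, it has exponential growth, so the surface is not homotopy equivalent to any elliptic Stein manifold. If it is abelian, the surface embeds acyclically into $\mathbb C^2$ or $\mathbb C\times\mathbb C^*$ by [R1].

For (3), the manifold $\mathbb C^3/F_2$ is Oka and has fundamental group $F_2$. In an increasing union of Stein domains, every compact set has a Stein neighbourhood. Theorem A(2) excludes this. $\square$

## 5. Proof of Theorem C

Suppose $\Gamma$ is the fundamental group of a Stein Oka manifold. By Corollary B and the hypothesis on $\Gamma$, it has polynomial growth. By Gromov's theorem [Gr2] it is virtually nilpotent.

The converse uses classical constructions. Let $\Gamma$ be finitely generated and virtually nilpotent. It has a torsion-free nilpotent normal subgroup $\Gamma_0$ with finite quotient $\Phi$. The group $\Gamma_0$ embeds in $N(\mathbb Z)$, where $N$ is the group of upper unitriangular matrices of some size [Se, Chapter 5]. The Krasner–Kaloujnine embedding $\Gamma\hookrightarrow\Gamma_0^\Phi\rtimes\Phi$ therefore gives
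$$\Gamma\subset W:=N(\mathbb Z)^\Phi\rtimes\Phi .$$

The group $W$ acts properly discontinuously on $N(\mathbb C)^\Phi$ by left translations and permutations of the factors. The quotient $P=N(\mathbb Z)\backslash N(\mathbb C)$ is an iterated principal $\mathbb C^*$-bundle over a point, as one sees from a central series that adds one matrix entry at a time. So $P$ is Stein by (F2).

Embed $\Phi$ in some $\mathrm{SL}_k(\mathbb C)$. Let $W$ act on
$$Z=N(\mathbb C)^\Phi\times\mathrm{SL}_k(\mathbb C),$$
acting on the last factor by left multiplication through $\Phi$. This action is properly discontinuous. It is also free, since an element with a fixed point has trivial image in $\Phi$ and is then a left translation.

The quotient
$$W\backslash Z=\Phi\backslash\bigl(P^\Phi\times\mathrm{SL}_k(\mathbb C)\bigr)$$
is Stein, and hence so is its covering $\Gamma\backslash Z$. Since $Z$ is a simply connected complex Lie group, $\Gamma\backslash Z$ is Oka and has fundamental group $\Gamma$.

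Finally, suppose $\Gamma$ is the fundamental group of a finite aspherical complex. Then $\Gamma$ is torsion-free, so its proper action on the contractible Lie group $N(\mathbb C)^\Phi$ is already free. The quotient is an Oka manifold and a $K(\Gamma,1)$. Its finite Galois covering associated with $\Gamma\cap N(\mathbb Z)^\Phi$ also covers $P^\Phi$. By (F2), the quotient is Stein. $\square$

## 6. Proof of Theorem D

First let $X$ be Stein, and use the notation of Section 3. Suppose that every bounded psh function on $\widetilde X$ is constant. Fix a nonempty finite set $S\subset\Gamma$ and a number $\theta\in(0,1)$.

As $c\to\infty$, the functions $w_c=u_{V,D_c}$ decrease to a bounded psh function on $\widetilde X$. It equals $-1$ on $V$, and hence everywhere. The open sets $\{w_c<-\theta\}$ therefore increase to $\widetilde X$. By compactness, there is $c$ with $\overline V\subset D_c$ and
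$$w_c<-\theta\quad\text{on }\bigcup_{s\in S}s\overline V.$$

Let $u$ be the function of Lemma 3.1 for this $c$. Suppose $u\le-\delta$ on $\gamma V$ for some $\delta>0$. Since $D_c$ is invariant, $\delta^{-1}u\circ\gamma$ is a competitor in the definition of $w_c$. Hence $u\le-\theta\delta$ on $\gamma sV$ for every $s\in S$.

By induction, $u\le-\theta^\ell$ on $\gamma V$ for all $\gamma\in S^\ell$. Lemma 3.1 now gives
$$|S^\ell|\,\mu(V)\le\mu\{u<-\theta^\ell/2\}\le2^nC\,\theta^{-n\ell}.$$
So $h(S)\le-n\log\theta$. Letting $\theta\to1$ shows that $\Gamma$ has subexponential growth. This proves the Stein case.

If $X$ is quasi-projective, Jouanolou's lemma [Jo, Lemme 1.5] gives a locally trivial bundle $X'\to X$ whose fibres are affine spaces and whose total space is affine, hence Stein. By the Stein case, the connected covering $X'\times_X\widetilde X$ carries a nonconstant bounded psh function. This function is constant on each affine fibre, so it descends to $\widetilde X$. Composing with local holomorphic sections shows that the descended function is psh. $\square$

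## 7. What remains open

These results do not decide whether a group of intermediate growth can be the fundamental group of a Stein Oka manifold. Nor do they decide whether every simply connected finite complex has a Stein Oka realization.
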